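# A short proof that few edges are influential in first-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dembin, Elboim and Peled studied the number of edges of $\mathbb Z^d$ that lie on the geodesic from $0$ to $v$ with probability at least $\epsilon$. They bounded it by a constant $C_\epsilon$, and also by $C\epsilon^{-2d/(d-1)}(\log\|v\|)^{d(d+1)/(d-1)}$. We give one short, self-contained argument for both bounds. It uses only the resampling of one edge, the Cauchy–Schwarz inequality and a sum over paths. The argument also removes the logarithmic factor and needs no density for the weights.

## 1. Introduction

Let $d\ge2$. Give the edges of $\mathbb Z^d$ independent weights $t_e\ge 0$ with a common atomless law $G$. The passage time $T(x,y)$ is the least total weight of a path from $x$ to $y$. Almost surely it is attained by a unique path, the geodesic $\gamma(x,y)$, which is self-avoiding. For a vertex set $A$, write $|\gamma(x,y)\cap A|$ for the number of vertices of the geodesic in $A$. Put

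$$
I_v(\epsilon)=\#\{e:\ \mathbb P(e\in\gamma(0,v))\ge\epsilon\}.
$$

Throughout, $\|v\|$ is the Euclidean norm, and constants $C,c>0$ depend only on $d$ and $G$.

### Previous results

Benjamini, Kalai and Schramm [2] asked whether the geodesic is unlikely to pass near the midpoint $v/2$. In the plane this was answered by Damron and Hanson [4], under an assumption on the limit shape, and unconditionally by Ahlberg and Hoffman [1]. The paper [2] also asked for a bound on the number of edges that have a sizeable probability of lying on the geodesic. The best results we know on this question in general dimension are the following.

**Theorem (Dembin, Elboim and Peled [5, Theorems 1.1 and 1.2]).** *Suppose that $G$ is supported on $[a,b]$, where $0<a<b<\infty$, and has a density bounded below by a positive constant on $[a,b]$. Then:*

* **(A)** *For each $\epsilon>0$, $\ \sup_v I_v(\epsilon)<\infty$.*
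* **(B)** *For all $\epsilon>0$ and $\|v\|\ge2$, $\ I_v(\epsilon)\le C\epsilon^{-\frac{2d}{d-1}}(\log\|v\|)^{\frac{d(d+1)}{d-1}}$.*

We know of no other proof and no later improvement. In [5, Section 1.2], the authors leave open whether the logarithm can be removed, and whether the results extend to general absolutely continuous laws with light tails.

### What is new

**Theorem 1.** *Let $d\ge 2$, and let $G$ be an atomless law on $[0,\infty)$ with finite second moment. For every $v\in\mathbb Z^d$ and every finite $A\subset\mathbb Z^d$,*

$$
\mathbb E\,|\gamma(0,v)\cap A|\le C\,|A|^{\frac{d+1}{2d}}. \tag{1}
$$

*Consequently, for every $v\in\mathbb Z^d$ and $\epsilon>0$,*

$$
I_v(\epsilon)\le C\,\epsilon^{-\frac{2d}{d-1}}. \tag{2}
$$

The bound (2) contains both (A) and (B), and it settles both of the points left open above. It does not locate the influential edges, so it does not solve the midpoint problem for $d\ge3$.

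Section 2 is the entire proof for atomless laws on $[a,b]\subset(0,\infty)$, and hence for every law covered by (A) and (B). The later sections are supplements. Section 3 checks the one estimate that needs more care for general $G$. Section 4 deduces stronger forms of the other two results of [5].

### Comparison and credit

The proof in [5] perturbs all the weights at once. It relies on a Mermin–Wagner type change-of-measure lemma from [6], and it treats (A) and (B) separately. For (B) it also needs a percolation estimate at scale $\log\|v\|$, a decomposition of the geodesic into blocks, a pigeonhole argument over scales to handle rare events, and a smoothing of the set of influential edges.

We estimate a covariance instead. The bounds are linear in the probabilities of interest, so there is no change of measure and no analysis of rare events, and no scale depends on $v$.

Several ideas come from earlier work.

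* From [5] we keep the comparison of $T(0,v)$ with its translates, the average over translates, and the linear bound on the length of a geodesic in a box. Averaging over translates goes back to [2].
* Bounding fluctuations from below by the response to single weights is due to Wehr and Aizenman [10] and to Newman and Piza [9]. Licea, Newman and Piza [8] applied it to a difference of two passage times.

The new ingredient is the choice of test variable. The covariance of $T(0,v)$ with $t_e$ controls the probability that $e$ is on the geodesic, except when $t_e$ is close to the bottom of the support. We therefore follow the geodesic to its next edge of larger weight, and multiply that edge's centred weight by the indicator that the edges passed on the way have small weight. This indicator has exponentially small $L^2$ norm, which pays for the sum over all possible routes.

## 2. Proof of Theorem 1

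Fix $v$ and a finite nonempty set $A$. Write

$$
T_h=T(h,v+h),\qquad \gamma_h=\gamma(h,v+h),\qquad \gamma=\gamma_0,\qquad Q_r=\{1,\dots,r\}^d .
$$

Let $m=\mathbb E t_e$ and $B=(\mathbb E t_e^2)^{1/2}$. Since $G$ is atomless, we can choose $s>0$ with

$$
\mathbb P(t_e\le s)=\delta:=(4d)^{-4}.
$$

Call $e$ *light* if $t_e\le s$, and *heavy* otherwise. Put $\kappa=\mathbb E[(s-t_e)_+^2]>0$.

We use two simple facts. First, $|T_0-T_h|\le T(0,h)+T(v,v+h)$ by the triangle inequality. For $h\in Q_r$, each term on the right is at most the weight of a fixed path with at most $dr$ edges. Hence

$$
\|T_0-T_h\|_{L^2}\le 2dBr\qquad(h\in Q_r). \tag{3}
$$

Second, there is a constant $M=M(d,G)$ such that, for every $r\ge1$,

$$
\mathbb E|\gamma\cap Q|\le Mr\qquad\text{for every translate $Q$ of $Q_r$.} \tag{4}
$$

For weights in $[a,b]$, the part of $\gamma$ between its first and last visits to $Q$ is a geodesic of weight at most $bd(r-1)$. It therefore has at most $bd(r-1)/a$ edges, and $M=bd/a$ works. This is our only use of the bounds $a,b$. For general $G$, (4) is proved in Section 3.

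### Step 1. Resampling one edge

**Lemma 2.** *Let $e$ be an edge, and let $L$ be an event determined by the weights of the other edges. For every $h\in\mathbb Z^d$,*

$$
\kappa\,\mathbb P(L,\ e\in\gamma_h,\ e\text{ heavy})\ \le\ \mathbb E\big[T_h\mathbf 1_L\,(t_e-m)\big]\ \le\ B^2\,\mathbb P(e\in\gamma_h).
$$

*Proof.* Replace $t_e$ by an independent copy $t_e'$, and let $T_h'$ and $\gamma_h'$ be the resulting passage time and geodesic. Put $\Delta=t_e-t_e'$. Using each geodesic as a competitor in the other environment gives

$$
\Delta\,\mathbf 1\{e\in\gamma_h\}\ \le\ T_h-T_h'\ \le\ \Delta\,\mathbf 1\{e\in\gamma_h'\}. \tag{5}
$$

Exchanging $t_e$ and $t_e'$ preserves the joint law and the event $L$, swaps $T_h$ with $T_h'$, and changes the sign of $\Delta$. Therefore

$$
\mathbb E[T_h\mathbf 1_L(t_e-m)]=\mathbb E[T_h\mathbf 1_L\Delta]=\mathbb E[\mathbf 1_L(T_h-T_h')\Delta_+].
$$

By (5), this lies between $\mathbb E[\mathbf 1_L\mathbf 1\{e\in\gamma_h\}\Delta_+^2]$ and $\mathbb E[\mathbf 1\{e\in\gamma_h'\}\Delta_+^2]$.

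If $e$ is heavy then $\Delta_+\ge(s-t_e')_+$, and $t_e'$ is independent of the original weights. This gives the lower bound. For the upper bound, note that $\Delta_+\le t_e$ and that $t_e$ is independent of $\gamma_h'$. ∎

### Step 2. Counting one pattern

Fix $k\ge0$ and a self-avoiding path $\pi$ from the origin with $k+1$ edges. Let $f$ be its last edge. Let $L_x$ be the event that the first $k$ edges of the translated path $x+\pi$ are light, and put

$$
N_\pi=\#\{x\in A:\ L_x\text{ occurs and $x+f$ is a heavy edge of }\gamma\}.
$$

We claim that

$$
\mathbb E N_\pi\le C\sqrt{k+1}\,(4d)^{-k}\,|A|^{\frac{d+1}{2d}}. \tag{6}
$$

Consider the test variable

$$
X=\sum_{x\in A}\xi_x,\qquad \xi_x=\mathbf 1_{L_x}\,(t_{x+f}-m).
$$

If $x+f$ is not an edge of $y+\pi$, then the centred variable $t_{x+f}-m$ is independent of $\mathbf 1_{L_x}\xi_y$, so $\mathbb E[\xi_x\xi_y]=0$. For each $x$ this leaves at most $k+1$ values of $y$. For these, $\mathbb E[\xi_x\xi_y]\le\mathbb E\xi_0^2\le\delta^kB^2$. Thus

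$$
\mathbb E X^2\le(k+1)\,\delta^kB^2|A|. \tag{7}
$$

Let $r\ge1$ be an integer and let $h\in Q_r$. Apply the lower bound of Lemma 2 to $T_0$ and the upper bound to $T_h$, and use Cauchy–Schwarz with (3) and (7):

$$
\begin{aligned}
\kappa\,\mathbb E N_\pi\ \le\ \mathbb E[T_0X]\ &=\ \mathbb E[T_hX]+\mathbb E[(T_0-T_h)X]\\
&\le\ B^2\sum_{x\in A}\mathbb P(x+f\in\gamma_h)+2dB^2r\sqrt{(k+1)\delta^k|A|}.
\end{aligned}
$$

Now average over $h\in Q_r$. If $e$ is an edge with an endpoint $y$, then translation invariance and (4) give

$$
\sum_{h\in Q_r}\mathbb P(e\in\gamma_h)\le\sum_{h\in Q_r}\mathbb P(y-h\in\gamma)\le Mr .
$$

Since $\sqrt\delta=(4d)^{-2}$, we obtain

$$
\mathbb E N_\pi\le C\Big(r^{1-d}|A|+r\sqrt{k+1}\,(4d)^{-2k}|A|^{1/2}\Big).
$$

Choosing $r=\lceil(4d)^k|A|^{1/(2d)}\rceil$ and using $d-1\ge1$ proves (6).

### Step 3. Summing over patterns

From a vertex $x\in\gamma\cap A$, follow $\gamma$ towards $v$ until it first crosses a heavy edge. If this happens, the path followed is $x+\pi$ for some $\pi$, and $x$ is counted by $N_\pi$.

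Otherwise $x$ is the end of a self-avoiding path of light edges starting at $v$, possibly of length zero. The expected number of such paths is at most $\sum_{k\ge0}(2d\delta)^k\le2$.

There are at most $(2d)^{k+1}$ paths $\pi$ with $k+1$ edges. So (6) gives

$$
\mathbb E|\gamma\cap A|\ \le\ 2+C|A|^{\frac{d+1}{2d}}\sum_{k\ge0}(2d)^{k+1}(4d)^{-k}\sqrt{k+1}\ \le\ C|A|^{\frac{d+1}{2d}},
$$

which is (1).

Finally, let $V=\{x:\mathbb P(x\in\gamma)\ge\epsilon\}$. By (1), every finite $A\subset V$ satisfies $\epsilon|A|\le C|A|^{(d+1)/(2d)}$. Hence $|V|\le(C/\epsilon)^{2d/(d-1)}$. An edge counted by $I_v(\epsilon)$ has both endpoints in $V$, so $I_v(\epsilon)\le d|V|$. This proves (2). ∎

## 3. The estimate (4) for general weights

This section is not needed for (A) or (B). Let $G$ be atomless with finite second moment. We prove (4) by two standard devices: path counting, as in [7], and edge-disjoint paths, as in [3].

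**Long paths are slow.** A self-avoiding path with $n$ edges and weight at most $sn/2$ has at least $n/2$ light edges. The probability that some such path starts in a given finite set $Q$ is therefore at most

$$
|Q|\,(2d)^n\,2^n\delta^{n/2}=|Q|\,(4d)^{-n}. \tag{8}
$$

By Borel–Cantelli, this also shows that geodesics exist. They are unique because $G$ is atomless.

Let $D_Q=\max_{x,z\in Q}T(x,z)$. Let $\Lambda_Q$ be the number of edges of $\gamma$ between its first and last visits to $Q$, or $0$ if there is no visit. This part of $\gamma$ has weight at most $D_Q$, so (8) gives

$$
\mathbb P(\Lambda_Q\ge n)\le|Q|(4d)^{-n}+\mathbb P(D_Q>sn/2).
$$

Summing over $n>n_0$, for any integer $n_0\ge0$, we get

$$
\mathbb E\Lambda_Q\le n_0+|Q|(4d)^{-n_0}+\frac2s\,\mathbb E D_Q. \tag{9}
$$

**Cubes have linear diameter.** Let $Q=y+Q_r$ and $z\in Q$. Every coordinate of $z$ exceeds the corresponding coordinate of $y$. For $i=1,\dots,d$, join $y$ to $z$ by raising the coordinates to their final values one after another, in the cyclic order $i,i+1,\dots,i-1$.

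These $d$ paths are edge-disjoint. Indeed, along an edge in direction $j$ of the $i$th path, exactly $(j-i)\bmod d$ of the other coordinates have their final values, so the edge determines $i$.

Each path has at most $dr$ edges. By Chebyshev's inequality, for $\lambda>0$ its weight exceeds $(md+\lambda)r$ with probability at most $dB^2/(\lambda^2r)$. Independence of the $d$ path weights and a union bound over the $r^d$ choices of $z$ give

$$
\mathbb P\Big(\max_{z\in Q}T(y,z)>(md+\lambda)r\Big)\le\big(dB^2/\lambda^2\big)^d .
$$

Since $D_Q\le2\max_{z\in Q}T(y,z)$, integrating over $\lambda\ge1$ yields $\mathbb E D_Q\le Cr$. Now (9) with $n_0=dr$ gives $\mathbb E|\gamma\cap Q|\le1+\mathbb E\Lambda_Q\le Cr$. This proves (4), and so Theorem 1 holds in full. ∎

Taking instead $Q=\{0,v\}$ and $n_0=0$ in (9) gives a bound that is immediate for weights in $[a,b]$:

$$
\sum_e\mathbb P(e\in\gamma)\le C\|v\|\qquad(v\ne0). \tag{10}
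$$

## 4. Two consequences

Let $G$ be as in Theorem 1. The first corollary improves the logarithmic factors in [5, Corollary 1.3].

**Corollary 3.** *Let $q=\frac{2d}{d-1}$, $\beta\ge1$ and $n=\|v\|\ge2$. With $C_\beta$ depending only on $d$, $G$ and $\beta$,*

$$
\sum_e\mathbb P(e\in\gamma(0,v))^\beta\le C_\beta
\begin{cases}
n^{(q-\beta)/(q-1)},&\beta<q,\\
\log n,&\beta=q,\\
1,&\beta>q.
\end{cases}
$$

*In particular, $\sum_e\mathbb P(e\in\gamma(0,v))^2\le Cn^{2/(d+1)}$.*

*Proof.* The case $\beta=1$ is (10), so let $\beta>1$. The sum equals $\beta\int_0^1\epsilon^{\beta-1}I_v(\epsilon)\,d\epsilon$. Split the integral at $\epsilon_0=n^{-1/(q-1)}$.

Below $\epsilon_0$, (10) gives $I_v(\epsilon)\le Cn/\epsilon$, so this range contributes at most $C_\beta n^{(q-\beta)/(q-1)}$. Above $\epsilon_0$, (2) bounds the contribution by $C_\beta\int_{\epsilon_0}^1\epsilon^{\beta-q-1}\,d\epsilon$. Evaluating this integral gives the three cases. ∎

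The second corollary is the transversal fluctuation bound of [5, Theorem 1.4], which strengthens a result of [8]. In [5] it requires $\ell\ge(\log\|v\|)^{d+2}$. Here a constant lower bound on $\ell$ suffices.

**Corollary 4.** *There are $c,\ell_0>0$, depending only on $d$ and $G$, such that the following holds whenever $\ell_0\le\ell\le\|v\|$. In expectation, at least $\ell/2$ vertices of $\gamma(0,v)$ lie in the slab $\{x:0\le x\cdot v/\|v\|\le\ell\}$ and at distance more than $c\ell^{1/(d+1)}$ from the line $\mathbb Rv$.*

*Proof.* Along the geodesic, $x\cdot v/\|v\|$ goes from $0$ to $\|v\|$ in steps of size at most $1$. So the geodesic has at least $\lfloor\ell\rfloor+1\ge\ell$ vertices in the slab.

Let $A$ be the set of lattice points of the slab within distance $c\ell^{1/(d+1)}$ of the line. If $c\le1$ and $\ell\ge\ell_0:=c^{-(d+1)}$, then this radius and $\ell$ are both at least $1$, and a volume comparison gives $|A|\le Cc^{d-1}\ell^{2d/(d+1)}$. By (1),

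$$
\mathbb E|\gamma(0,v)\cap A|\le Cc^{(d^2-1)/(2d)}\,\ell,
$$

with $C$ independent of $c$. For small enough $c$ this is at most $\ell/2$. ∎
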